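# The large time behavior of the planar relativistic Vlasov–Maxwell system near vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the relativistic Vlasov–Maxwell system for one species in two space dimensions, for small data and without symmetry. We show that the momenta grow like $\log t$ and that the charge density decays at the exact rate $t^{-2}(\log t)^2$. Moreover, $p/\log t$ converges along almost every trajectory, and the law of the limit depends only on the total charge. The proof treats large times as the inertialess limit of a Vlasov equation with friction on the hyperbolic plane.

## 1 Introduction

We consider identical charged particles that move in the plane, without collisions, in the electromagnetic field which they generate. Let $f(t,x,p)\ge0$ be their density at position $x\in\mathbb R^2$ and momentum $p\in\mathbb R^2$. We set
$$p^0=\sqrt{1+|p|^2},\qquad \hat p=p/p^0,\qquad \rho=\int f\,dp,\qquad j=\int\hat pf\,dp .$$
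With $a^\perp=(-a_2,a_1)$, the relativistic Vlasov–Maxwell system reads
$$
\begin{gathered}
\partial_tf+\hat p\cdot\nabla_xf+(E-B\hat p^\perp)\cdot\nabla_pf=0,\\
\partial_tE=-\nabla^\perp B-j,\qquad \partial_tB=-\operatorname{curl}E,\qquad \operatorname{div}E=\rho .
\end{gathered}\tag{1.1}
$$
The total charge $M=\int\rho\,dx$ is conserved.

In three dimensions, small solutions disperse at the rate of free transport [GS87]. Sharp asymptotics and modified scattering have been obtained among others in [Big20], [Big25] and [MPB26]. There the force on a particle is integrable in time. In the plane it is of order $1/t$, and free transport is not a valid approximation.

Global existence in the plane was proven in [GS98], see also [LS16]. These works do not determine the large time behavior. For screened electrostatic interactions, small solutions scatter [IRW24]. The closest result to ours is [BMP22], which treats the radially symmetric electrostatic problem for data of any size with angular momenta bounded away from zero. It shows that the maximal momentum is of order $\log t$ and that $t^{-2}\lesssim\|\rho\|_\infty\lesssim t^{-1}$. It leaves open the rate of the density, the growth of individual momenta and the existence of a limit distribution. Without symmetry, we are not aware of any description of the large time behavior of (1.1), even for small data.

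### 1.1 Main result

Let $f_0\ge0$, $E_0$ and $B_0$ be smooth, with $M>0$ and $\operatorname{div}E_0=\int f_0\,dp$. We assume
$$
\operatorname{supp}f_0\subset\{|x|,|p|\le R_0\},\qquad (E_0,B_0)=\Big(\frac{Mx}{2\pi|x|^2},0\Big)\quad\text{for }|x|\ge R_0 .\tag{1.2}
$$
By Gauss's law the field cannot have compact support, so we ask for a compact perturbation of the Coulomb field.

**Theorem 1.1.** *For every $R_0>0$ there is $\varepsilon_0>0$ with the following property. Assume (1.2) and $\varepsilon:=\|f_0\|_{C^{10}}+\|(E_0,B_0)\|_{C^{10}}\le\varepsilon_0$. Then the solution of (1.1) is global, and there is $C_0$, depending on the data, such that the following holds.*

*(i) For all large $t$,*
$$
\frac{\log t}{C_0}\le\max_{\operatorname{supp}f(t)}|p|\le C_0\log t,\qquad
\frac{(\log t)^2}{C_0t^2}\le\|\rho(t)\|_\infty\le C_0\frac{(\log t)^2}{t^2}.
$$

*(ii) For all large $t$ and $|x|\le t/2$,*
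$$\rho\le \frac{C_0}{t^2\log t},\qquad |E|+|B|\le \frac{C_0}{t\sqrt{\log t}} .$$

*(iii) Along the characteristic starting at $(x,p)$, the limit $v_\infty(x,p)=\lim_{t\to\infty}p(t)/\log t$ exists for $f_0$-almost every $(x,p)$. For all bounded continuous $\varphi$,*
$$
\iint\varphi(v_\infty)f_0\,dx\,dp=\int_{|v|\le M/2\pi}\varphi(v)\,\frac{dv}{|v|}.
$$

Formally, a particle of a radial cloud that encloses the charge $m$ feels the force $m/(2\pi t)$. Hence $|p|\approx m\log t/(2\pi)$, with $m$ uniformly distributed in $[0,M]$. The particles lag behind the light cone by a distance of order $t/(\log t)^2$, which explains the rate for $\rho$. The theorem shows that small clouds of any shape behave in this way. We do not treat large data or several species, and we do not prove scattering of $f$ itself.

### 1.2 Idea of the proof

We foliate the light cone by hyperboloids, as in [Kla85], and use the logarithm $s$ of the proper time. As with the rescalings of [DR01], the expansion then appears as friction. The momentum $u$ of a particle relative to the expansion satisfies
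$$D_su=-u+\mathcal E-\mathcal Bw^\perp ,$$
where $w$ is its velocity on the hyperbolic plane and $\mathcal E,\mathcal B$ are the rescaled fields.

We analyze this equation with the idea of Höfer [Höf18] for the inertialess limit of the Vlasov–Stokes equations. As long as friction dominates the gradient of the force, the particles at a given point can be parametrized by their initial velocity. The contraction of phase space then concentrates the velocities and leaves the spatial density $\sigma$ under control. In our case $u\approx\mathcal E$ and $\operatorname{div}\mathcal E=\sigma$. Thus $\dot\sigma\approx-\sigma^2$, which suggests $\sigma\le1/s$.

The inertial correction to $\dot\sigma/\sigma$ is of order $|\nabla\mathcal E|^2$. We therefore propagate the bound $|\nabla\mathcal E|\le\kappa s^{-1/2}$ for a small $\kappa$. To recover it, we split the field into three parts.

- The Coulomb part loses a logarithm of a Hölder norm of $\sigma$. Keeping the exact constant, we recover the bound with the factor $2/\pi<1$.
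- The induced part is small because the particles are slow in the new variables. Here we use the integration by parts of [GS86], in the form of [BGP03].
- The harmonic part is the tail of the radiation emitted earlier, and it has no a priori decay. We show that it forces a loss of energy. On the other hand, the bound on $\sigma$ forces the particles to take up all the available Coulomb energy, up to a small constant. Hence the harmonic part is square integrable in $s$.

Identifying a profile from a density bound and one moment is an argument known for the aggregation equation [BLL12].

### 1.3 Plan of the paper

In Section 2, we change variables and decompose the electric field. In Section 3, we prove estimates for the density and the fields up to a time $s_*$. In Section 4.1, we estimate the radiated energy. In Section 4.2, we prove convergence to the limit profile for $s<s_*$. In Section 4.3, we show $s_*=\infty$ and prove Theorem 1.1.

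## 2 Reformulation as a Vlasov equation with friction

We write $C$ for absolute constants and fix an absolute, sufficiently small $\kappa>0$. The constants $C_*$, $c$ and those implicit in $\lesssim$ and $O(\cdot)$ may depend on $\kappa$ and $R_0$, but not on $\varepsilon$ or on time. "For large $s$" means $s\ge s_0(\kappa,R_0)$. We choose $\varepsilon_0$ last. In particular $M\le1$.

### 2.1 Hyperbolic variables

We shift time so that the data are posed at $t=R_0+1$. For $|x|\ge t-1$, we then have $f=0$, and the field is the Coulomb field.

Let $\mathbb H\subset\mathbb R^{1+2}$ be the unit hyperboloid, with points $y=(\cosh r,\sinh r\cos\vartheta,\sinh r\sin\vartheta)$. The centered ball $B_r$ has area $2\pi(\cosh r-1)$. For a constant $\tau_0$ chosen below, we write
$$
(t,x)=\tau y,\qquad s=1+\log\frac\tau{\tau_0},\qquad P:=(p^0,p)=\sqrt{1+|u|^2}\,y+u,\qquad w=\frac u{\sqrt{1+|u|^2}},
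$$
with $u\in T_y\mathbb H$. Let $\mathcal F=(\mathcal E,\mathcal B)$ be $\tau$ times the field measured by an observer with velocity vector $y$. Set
$$g=\tau^2f,\qquad \sigma=\int g\,du,\qquad J=\int wg\,du .$$
The Minkowski metric is $\tau^2(-ds^2+dy^2)$, and the field two-form is $\tau(\mathcal E\wedge ds+\mathcal B\,\mathrm{vol}_{\mathbb H})$. Hence Maxwell's equations become
$$
\partial_s\mathcal E=-\nabla^\perp\mathcal B-J,\qquad \partial_s\mathcal B+\mathcal B=-\operatorname{curl}\mathcal E,\qquad\operatorname{div}\mathcal E=\sigma, \tag{2.1}
$$
where from now on all operators are those of $\mathbb H$. The measure $g\,dy\,du$ has mass $M$ and is transported by the characteristics
$$
\dot y=w,\qquad \dot P=(\mathcal E\cdot w)y+\mathcal E-\mathcal Bw^\perp .\tag{2.2}
$$
With $D_s$ the covariant derivative along the curve, the tangential part of the second equation is
$$
D_su=-u+\mathcal E-\mathcal Bw^\perp .\tag{2.3}
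$$

We regard $\mathbb H$ as the affine group of the line and fix a left invariant orthonormal frame $X_1,X_2$. Its connection coefficients, commutators and divergences are constant. The symbol $\partial$ stands for any of $\partial_s,X_1,X_2$. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb H)$, and $[\cdot]$ for the Hölder seminorm of exponent $1/4$, applied to components in this frame. Matrices carry the operator norm.

**Lemma 2.1.** *There is $\tau_0=\tau_0(\kappa,R_0)$ such that, for every $s_1$ and all sufficiently small $\varepsilon$, the solution exists for $s\le s_1$ and $|u|\le\kappa$ on $\operatorname{supp}g(1)$. On $[1,s_1]$, both $g$ and $\mathcal F$ tend to zero in $C^4$ as $\varepsilon\to0$. Moreover,*
$$
g=0,\qquad\mathcal B=0,\qquad\mathcal E=\frac{M}{2\pi\sinh r}\,\partial_r\qquad\text{for }r\ge s+\log\tau_0 .\tag{2.4}
$$
*The solution can be continued as long as $\mathcal F$ and $\nabla\mathcal F$ stay bounded.*

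**Proof.** The quantity $\tau|u|$ is the Lorentzian length of $(t,x)\wedge P$. Under free motion it is conserved and bounded in terms of $R_0$. Choose $\tau_0\ge R_0+1$ such that free motion gives $|u|\le\kappa/2$ at $s=1$.

The region $\{t\ge R_0+1,\ |x|\le t-1,\ s\le s_1\}$ is compact. The first assertions therefore follow from the standard energy estimates in $H^{10}$. Since $t-|x|=\tau e^{-r}$, (2.4) follows from finite speed of propagation. Finally, a Lipschitz bound on $\mathcal F$ controls the support and the gradient of $g$ through the characteristics, and the usual tame energy estimates then control all Sobolev norms. ∎

### 2.2 Estimates for the electric field

Let $z=\tanh(r/2)e^{i\vartheta}$ be the coordinate of the Poincaré disc. The operator $G=(-\Delta)^{-1}$ has the kernel
$$-\frac1{2\pi}\log\tanh\frac d2=-\frac1{2\pi}\log\Big|\frac{z-z'}{1-z\bar z'}\Big|,\qquad d=\operatorname{dist}(y,y').$$
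We define the Coulomb, induced and harmonic fields by
$$
\mathcal E_C=-\nabla G\sigma,\qquad \mathcal E_I=\nabla^\perp G(\partial_s\mathcal B+\mathcal B),\qquad \mathcal E_H=\frac1\pi\nabla\int\log|1-z\bar z'|\,\sigma(y')\,dy' .
$$

**Lemma 2.2.** *We have $\mathcal E=\mathcal E_C+\mathcal E_I+\mathcal E_H$. With $\mu_m=\int z^m\sigma\,dy$,*
$$
\|\mathcal E_H\|_2^2=\frac1\pi\sum_{m\ge1}\frac{|\mu_m|^2}m,\qquad \|\mathcal E_H\|_{H^1}+\|\mathcal E_H\|_{W^{2,\infty}}\le C\|\mathcal E_H\|_2. \tag{2.5}
$$
*If $\sigma$ is supported in $\overline{B_r}$, then on $\partial B_r$*
$$
(\mathcal E_C+\mathcal E_H)\cdot\partial_r\le\frac M{2\pi\sinh r}+\frac12\|\sigma\|_\infty. \tag{2.6}
$$

**Proof.** Let $\mathcal P(\zeta)=(1-|\zeta|^2)/|1-\zeta|^2$. Since $\sinh r\,\partial_r=|z|\partial_{|z|}$, for $r$ as in (2.6) we have
$$
\sinh r\,(\mathcal E_C+\mathcal E_H)\cdot\partial_r=\frac M{2\pi}+\frac1{4\pi}\int\big(\mathcal P(z'/z)-\mathcal P(z\bar z')\big)\sigma(y')\,dy' .
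$$
The Poisson kernel $\mathcal P$ is positive and has angular mean one. This gives (2.6).

For $|z|=1$ the integral vanishes. By (2.1) and (2.4), the one-form associated with $\mathcal E-\mathcal E_C-\mathcal E_I-\mathcal E_H$ is closed and coclosed in the disc. It is smooth up to the boundary, where its normal component is zero. Hence it vanishes.

The identity in (2.5) follows by expanding the logarithm. The inequality follows from interior estimates for harmonic functions on unit balls. ∎

The constant $1/\pi$ in the next lemma is essential.

**Lemma 2.3.** *For $h\in C_c^\infty(\mathbb H)$ and $0<\ell\le1$,*
$$
\begin{gathered}
\|\nabla Gh\|_{H^1}\le C\|h\|_2,\qquad \|\nabla Gh\|_\infty\le C(\|h\|_2+\|h\|_\infty),\\
[\nabla^2Gh]\le C(\|h\|_2+\|h\|_\infty+[h]),
\end{gathered}
$$
*and*
$$
\|\nabla^2Gh\|_\infty\le\frac{\sup h-\inf h}\pi\log\frac1\ell+C\big(\ell^{1/4}[h]+\|h\|_2+\|h\|_\infty\big).\tag{2.7}
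$$

**Proof.** The first bound follows from $-\Delta\ge1/4$ and Bochner's formula. For $d\ge1$, the derivatives of the kernel are bounded by $Ce^{-d}$, which is square integrable. Together with the local potential and Schauder estimates, this gives the next two bounds.

On a unit vector, the Hessian of the kernel equals $\cos(2\alpha)\cosh d/(2\pi\sinh^2d)$, where $\alpha$ is the angle to the direction of $y'$. The function $\cos2\alpha$ has mean zero, and its positive part has integral $2$. So the region $\ell\le d\le1$ contributes at most
$$\frac{\sup h-\inf h}{\pi}\int_\ell^1\coth a\,da .$$
The region $d\le\ell$ and the local term contribute at most $C\ell^{1/4}[h]+\|h\|_\infty$. ∎

## 3 Uniform estimates on $\sigma$, $\mathcal E$ and $\mathcal B$

Let $[1,s_*)$ be the maximal interval on which the solution exists and
$$
\|\mathcal E\|_q,\ \|\nabla\mathcal E\|_q,\ \|\mathcal B\|_q,\ \|\partial\mathcal B\|_q\le b(s):=\kappa s^{-1/2}\qquad\text{for }q=2,\infty. \tag{3.1}
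$$
By Lemma 2.1, $s_*\to\infty$ as $\varepsilon\to0$. Until we have shown $s_*=\infty$, all times are smaller than $s_*$. No constant depends on $s_*$. Note that $\sigma=\operatorname{div}\mathcal E\le2b$.

### 3.1 Estimates for the characteristics

For $\xi\in\mathbb R^2$ with $|\xi|\le\kappa$, we call the characteristics with $u(1)=\xi^iX_i$ the *layer* $\xi$. The following counterpart of [Höf18, Lemma 3.4] says that each layer passes exactly once through every point. We state it in multiphase form, for which see [BEH26].

**Lemma 3.1.** *Each layer projects to a flow of diffeomorphisms of $\mathbb H$. Let $u_\xi$ and $w_\xi$ be its momentum and velocity fields, and $A_\xi=\nabla u_\xi$. Let $n_\xi$ be the density obtained by transporting $g(1,\cdot,\xi^iX_i)$. Then*
$$
\int\varphi(u)g\,du=\int\varphi(u_\xi)n_\xi\,d\xi\tag{3.2}
$$
*for continuous $\varphi$, and*
$$
|u_\xi|+|A_\xi|\le Cb,\qquad \log\Lambda(s):=\int_1^s\sup_\xi\|A_\xi\|_\infty\,ds'\le2\kappa\sqrt s+C\log2s .\tag{3.3}
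$$
*Let $Z_\xi$ be the trajectory of the layer $\xi$ through a given point $(s,y)$. Then, for $s'\le s$,*
$$
\|u_\xi(s')-u_{\xi'}(s')\|_\infty+\operatorname{dist}(Z_\xi(s'),Z_{\xi'}(s'))\le Ce^{-s'/2}. \tag{3.4}
$$
*Along each trajectory, dropping the index,*
$$
\frac d{ds}\big(ne^{-\operatorname{tr}A}\big)=(Q-\sigma)\,ne^{-\operatorname{tr}A},\tag{3.5}
$$
*where $|Q|\le C\kappa^2/s$ and*
$$
\big|Q-\operatorname{tr}(A^2)+|u|^2\big|\le C(|u|+|A|)\big(|\mathcal B|+|\nabla\mathcal B|+|u|^2\big).\tag{3.6}
$$

**Proof.** By (2.3), $\frac d{ds}|u|\le-|u|+b$, so $|u|\le Cb$. As long as the layer is a graph, we differentiate (2.3). Since the curvature is $-1$, we get
$$
D_sA=-A+\nabla\mathcal E-A\nabla w+(w\cdot u)\operatorname{Id}-w\otimes u-\nabla(\mathcal Bw^\perp).\tag{3.7}
$$
Here $|\nabla w|\le|A|$ and $|\nabla w-A|\le C|u|^2|A|$. Thus
$$\tfrac d{ds}|A|\le-|A|+b+C(|A|^2+b^2),\qquad |A(1)|\le C\kappa .$$
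For small $\kappa$, a continuity argument gives $|A|\le Cb$, and Duhamel's formula then gives (3.3).

In particular, the Jacobian of the projected flow never vanishes. The flow moves points by a bounded distance, so it is proper and hence a diffeomorphism. Formula (3.2) is a change of variables.

The difference of two layers satisfies
$$D_s\delta u=-\delta u-A_{\xi'}\delta w-\mathcal B\,\delta w^\perp ,$$
so $|\delta u|\le Ce^{-s/2}$. The distance $a$ of the two trajectories satisfies $|\dot a|\le a/4+Ce^{-s'/2}$ and $a(s)=0$. This gives (3.4).

Finally, $\dot n=-n\operatorname{div}w$. The trace of (3.7) yields (3.5) with
$$Q=\operatorname{tr}(A-\nabla w)+\operatorname{tr}(A\nabla w)-w\cdot u+\operatorname{div}(\mathcal Bw^\perp),$$
which satisfies the stated bounds. ∎

For quantities that may depend on the layer, we write
$$\|h\|_{L^q_g}^q=\iint|h_\xi|^qn_\xi\,dy\,d\xi .$$
This measure is transported along the trajectories.

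### 3.2 Estimates for the magnetic field

Let $R(s)$ be the smallest $R\ge5+\log\tau_0$ such that $\sigma$ is supported in $\overline{B_R}$ up to time $s$. We define
$$
S=\int(|u|+|\mathcal F|+|\partial\mathcal F|)\,g\,du,\qquad N(s)=1+\sup\frac{\int|n_\xi(\eta)-n_\xi(\eta')|\,d\xi}{\operatorname{dist}(\eta,\eta')^{1/4}},
$$
where the supremum is over $\eta\ne\eta'$ in $[\max\{1,s-2\},s]\times\mathbb H$. By (2.1), (3.1) and (3.3), $S\le Cb\sigma$.

**Lemma 3.2.** *We have $[\partial\mathcal B]\lesssim N$. For $s\ge5$ there is a decomposition*
$$\mathcal B=\sum_{\lambda=1,\frac12,\frac14,\dots}\mathcal B_\lambda+\sum_{k\ge2}\mathcal B^k ,$$
*where $\mathcal B_\lambda$ vanishes for $r>R+2$ and $\mathcal B^k$ vanishes for $r>R+k+1$. For $1\le q\le\infty$ and $k<s-3$,*
$$
\begin{aligned}
\lambda^{-1}\|\mathcal B_\lambda\|_q+\|\partial\mathcal B_\lambda\|_q&\le C\sup_{[s-2,s]}\|S\|_q,\\
\|\mathcal B^k\|_q+\|\partial\mathcal B^k\|_q&\le C\sup_{[s-k-1,s]}\|S\|_q .
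\end{aligned}\tag{3.8}
$$
*For all $\lambda$ and $k$,*
$$
\begin{gathered}
\|\partial\mathcal B_\lambda\|_\infty\lesssim\lambda^{1/4}N,\qquad \|\mathcal B^k\|_2+\|\partial\mathcal B^k\|_2\lesssim e^{-k/6},\\
\|\mathcal B^k\|_\infty+\|\partial\mathcal B^k\|_\infty+e^{-R}\|\partial_\vartheta\mathcal B^k\|_\infty\lesssim e^{-k/3}.
\end{gathered}\tag{3.9}
$$

**Proof.** For $s\le5$ the Hölder bound follows from Lemma 2.1. By (2.1),
$$(\partial_s^2+\partial_s-\Delta)\mathcal B=\operatorname{curl}J .$$
The operator on the left is $\tau^2$ times the flat wave operator. Its retarded kernel between $\eta=(s,y)$ and $\eta'=(s',y')$ is therefore
$$
\Phi(\eta,\eta')=\frac{e^{-\theta/2}}{2\sqrt2\,\pi}(\cosh\theta-\cosh d)_+^{-1/2},\qquad\theta=s-s'>0 .
$$
Multiplying $\mathcal B$ by a cutoff in time, we can write $\mathcal B=\int\Phi h\,d\eta'$ for $s\ge2$. Here $h=0$ for $s'\le1$ and $h=\operatorname{curl}J$ for $s'\ge2$. On $[1,5]$, $h$ is bounded in $C^2$ and supported in $\overline{B_{5+\log\tau_0}}$.

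We split $\Phi$ smoothly into pieces supported in $\lambda/2\le\theta\le2\lambda$ and in $|\theta-k|\le1$. This defines the decomposition. For the pieces with index $k$ we put $\lambda=1$.

*Step 1: the kernels.* For the two types of pieces, let $(\beta,\omega)=(\lambda^2,\lambda^3)$ and $(\beta,\omega)=(e^k,e^k)$ respectively. Put
$$\Theta=(\cosh\theta-\cosh d)/\beta .$$
Near the support of the piece, frame derivatives of order $m\ge1$ of $\Theta$ in $\eta$ and $\eta'$ are bounded by $C_m\lambda^{-m}$.

Let $\mathcal K$ be the class of kernels $\omega^{-1}a(\eta,\eta',u)\Theta_+^{-1/2}$, where $a$ has the same support in $\theta$ as the piece and satisfies $|\partial^m\nabla_u^la|\le C_{m,l}\lambda^{-m}$. The piece itself belongs to $\lambda^2\mathcal K$.

The support has measure at most $C\omega$, and $|\partial_{s'}\Theta|$ is comparable to $1/\lambda$. Hence the kernels $K\in\mathcal K$ have a majorant $\bar K(\theta,d)$, independent of $u$, with
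$$
\int\bar K\,d\eta'\le C,\qquad\|\bar K\|_{L^{3/2}(d\eta')}\le C\omega^{-1/3},\tag{3.10}
$$
and they satisfy
$$
\int\sup_u|K(\eta_1,\eta',u)-K(\eta_2,\eta',u)|\,d\eta'\le C\big(\operatorname{dist}(\eta_1,\eta_2)/\lambda\big)^{1/2}.\tag{3.11}
$$

Let $T=\partial_{s'}+w^iX_i'$, with the components of $u$ frozen. Since $|w|\le1/2$, and $d\le\theta$ on the support,
$$|T\Theta|\ge\frac{\sinh\theta}{2\beta}\ge\frac1{C\lambda}.$$
In the sense of distributions, $\partial\Theta_+^{-1/2}=(\partial\Theta/T\Theta)\,T\Theta_+^{-1/2}$. Thus, for derivatives in either variable,
$$
\partial\mathcal K\subset T\mathcal K+\lambda^{-1}\mathcal K .\tag{3.12}
$$

*Step 2: integration by parts.* Consider a piece $\Phi_*$ that only involves $s'\ge2$. Its contribution is $\mathcal B_*=-\iint\nabla'^\perp\Phi_*\cdot w\,g\,du\,d\eta'$. By (3.12),
$$
\partial\nabla'^\perp\Phi_*=K_0+\lambda TK_1+\lambda^2T^2K_2,\qquad K_i\in\mathcal K .\tag{3.13}
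$$
Write (2.3) in components as $\dot u=\Gamma(\eta',u)$. Then $\nabla_u\Gamma$ is bounded, and
$$|\Gamma|+|T\Gamma|\le C(|u|+|\mathcal F|+|\partial\mathcal F|).$$
The Vlasov equation states that $\iint T\varphi\,g=-\iint\Gamma\cdot\nabla_u\varphi\,g$. We apply it once to the term with $K_1$ and twice to the term with $K_2$. The commutator of $\nabla_u$ and $T$ is a frame derivative and is handled by (3.12). The result is a finite sum
$$
\partial\mathcal B_*=\iint K_0\cdot w\,g+\lambda\sum_i\iint K_i'\,m_i\,g,\tag{3.14}
$$
with $K_i'\in\mathcal K$ and $|m_i(\eta',u)|\le C(|u|+|\mathcal F|+|\partial\mathcal F|)$. One integration by parts gives in the same way $|\mathcal B_*|\le C\lambda\int\bar KS\,d\eta'$. Schur's test now yields (3.8).

*Step 3: the pieces $\mathcal B^k$.* For $k\ge s-3$ we use (3.12) with $u=0$ and move $T=\partial_{s'}$ onto $h$. Thus, for every $k$, both $\mathcal B^k$ and $\partial\mathcal B^k$ are given by kernels in $\mathcal K$ acting on functions bounded in $L^1\cap L^\infty$.

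By (3.10), they are $O(1)$ in $L^1$ and $O(e^{-k/3})$ in $L^\infty$. Interpolation gives the $L^2$ bound. By (3.11) they are bounded in $C^{1/2}$, so $[\partial\mathcal B^k]\lesssim e^{-k/6}$.

For the angular derivative we use $\partial_\vartheta\Phi_*=-\partial_{\vartheta'}\Phi_*$. On $B_R$, the frame components of $\partial_{\vartheta'}$ and their derivatives are $O(e^R)$. So the same argument applies with this additional factor.

*Step 4: the pieces $\mathcal B_\lambda$.* We integrate (3.13) in $\eta'$. By left invariance, the left side gives zero and $\int K_0\,d\eta'$ does not depend on $\eta$. Since $T$ has constant divergence, $\int K_0\,d\eta'=O(\lambda)$.

By (3.2), the first term in (3.14) equals
$$\iint K_0(\eta,\eta',u_\xi(\eta'))\cdot w_\xi(\eta')\,n_\xi(\eta')\,d\eta'\,d\xi .$$
Let $\eta_1,\eta_2$ be points at time $s$ with distance $\delta\le\lambda$. We subtract the same expression with $u_\xi,w_\xi,n_\xi$ frozen at $\eta_1$. The frozen expression is $O(\lambda)$ and independent of $\eta$.

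The field $u_\xi$ is uniformly Lipschitz in space and time. By (3.10), (3.11) and the definition of $N$, the remainder is $O(\lambda^{1/4}N)$, and its increment from $\eta_1$ to $\eta_2$ is $O(\lambda^{1/4}N(\delta/\lambda)^{1/2})$. The other terms in (3.14) satisfy the same bounds. This completes (3.9). Finally,
$$\sum_\lambda\lambda^{1/4}\min\{1,(\delta/\lambda)^{1/2}\}\le C\delta^{1/4},$$
which gives $[\partial\mathcal B]\lesssim N$. ∎

### 3.3 Higher order estimates

The Hölder norms may grow. We show that their growth is essentially that caused by the stretching $\Lambda$ from (3.3).

**Lemma 3.3.** *Let $\Sigma(s)$ be the supremum of $\|\sigma\|_\infty$ over $[\max\{1,s-2\},s]$. Then*
$$
N+[\nabla\mathcal E]+[\partial\mathcal B]+\sup_\xi\big([A_\xi]+[n_\xi]\big)\lesssim s^3\Lambda^{1/4}\exp\Big(C_*\int_1^s\Sigma\,ds'\Big).\tag{3.15}
$$

**Proof.** Let
$$H=1+[\nabla\mathcal E]+[\partial\mathcal B],\qquad I(s)=1+\int_1^sH\Lambda^{-1/4}\,ds' .$$
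Lemmas 2.2, 2.3 and 3.2 give $H\lesssim N$.

Two trajectories of one layer with distance $\delta$ at time $s$ have distance at most $\delta\Lambda(s)/\Lambda(s')$ at time $s'\le s$. In components, (3.7) reads
$$\dot A=-A+\nabla\mathcal E+\Psi(u,A,\mathcal B,\nabla\mathcal B),$$
where $\Psi$ is smooth and vanishes to second order at zero. The components of $A(1)$ are constant. Hence
$$
[A(s)]\lesssim\Lambda(s)^{1/4}\int_1^se^{-(s-s')/2}H\Lambda^{-1/4}\,ds' ,
$$
and therefore $\int_1^s[\operatorname{div}w]\Lambda^{-1/4}\,ds'\lesssim I(s)$.

Along a trajectory, $n=n(1)\exp(-\int\operatorname{div}w)$. The computation leading to (3.5) shows that the exponential is at most $Cs^{C\kappa^2}\le Cs$. For $a,a'\ge0$ we have
$$|ae^{-\alpha}-a'e^{-\alpha'}|\le|a-a'|\max\{e^{-\alpha},e^{-\alpha'}\}+(ae^{-\alpha}+a'e^{-\alpha'})|\alpha-\alpha'| .$$
Thus, for $\eta,\eta'$ at time $s$,
$$
|n_\xi(\eta)-n_\xi(\eta')|\lesssim\Lambda^{1/4}\operatorname{dist}(\eta,\eta')^{1/4}\big(s+(n_\xi(\eta)+n_\xi(\eta'))I\big).
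$$
Since $|\dot n|\le Cn$ along trajectories, this extends to points at different times in $[s-2,s]$.

Integrating in $\xi$ gives $N\lesssim\Lambda^{1/4}(s+\Sigma I)$. Hence $\dot I\lesssim s+\Sigma I$. Gronwall's inequality and $n_\xi\lesssim s$ yield (3.15). ∎

### 3.4 Estimates for the particle density

The layers approach each other exponentially fast, while the Hölder norms grow more slowly. We can therefore add the equations (3.5) over all layers. Besides the supremum of $\sigma$, we will need the excess
$$D(s)=\int\big((s+\log s)\sigma-1\big)_+\,dy .$$

**Lemma 3.4.** *For large $s$,*
$$\|\sigma\|_\infty\le\frac{1+C\kappa^2}s .\tag{3.16}$$
*The left side of (3.15) is $O(s^{C_*}\Lambda^{1/4})$, and*
$$
D(s)\lesssim1+s\|A\|_{L^1_g}+\int_1^s\Big(\big\|e^{\operatorname{tr}A}-1-\tfrac1{s'}\big\|_{L^1_g}+s'\|Q\|_{L^1_g}\Big)ds' .\tag{3.17}
$$

**Proof.** Since $\sigma\le2b$, the norms in (3.15) are $O(e^{C_*\sqrt s})$. Interpolating with (3.4), we get $\|A_\xi-A_{\xi'}\|_\infty\lesssim e^{-cs}$.

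Fix $(s,y)$ with $\sigma(s,y)>0$, and let $Z_\xi$ be as in (3.4). The values of $\sigma$, $A$ and $Q$ along any two of these trajectories differ by $O(e^{-cs'})$. So do $n_{\xi'}(s',Z_\xi)$ and $n_{\xi'}(s',Z_{\xi'})$. Define $\nu>0$ by
$$
\frac1{\nu(s')}=\int\big(n_{\xi'}e^{-\operatorname{tr}A_{\xi'}}\big)(s',Z_{\xi'}(s'))\,d\xi' .
$$
Along any fixed $Z_\xi$ we then have $\sigma=e^{\operatorname{tr}A}/\nu+O(e^{-cs'})$. Hence (3.5) gives
$$
\dot\nu=e^{\operatorname{tr}A}-\big(Q+O(e^{-cs'})\big)\nu .\tag{3.18}
$$
At the final time all trajectories meet. Therefore
$$\sigma(s,y)\nu(s)=e^{\operatorname{tr}A}+O(e^{-cs}),$$
and this product lies between $e^{-Cb}$ and $e^{Cb}$.

Using $|Q|\le C\kappa^2/s'$ in (3.18), we find
$$\nu(s)\ge(1-o(1))\int_{\sqrt s}^s(s'/s)^{C\kappa^2}\,ds'\qquad\text{as }s\to\infty .$$
This proves (3.16), after increasing $C$. Inserting (3.16) into (3.15) gives the second assertion.

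Finally, let $\bar\nu=s'+\log s'$. Where $\nu<\bar\nu$, (3.18) implies
$$
\tfrac d{ds'}(\bar\nu-\nu)\le\big|e^{\operatorname{tr}A}-1-\tfrac1{s'}\big|+2s'\big(|Q|+O(e^{-cs'})\big).
$$
At time $s$ we have $(\bar\nu-1/\sigma)_+\lesssim(\bar\nu-\nu)_++s|A|+1$. Since $D=\|(\bar\nu-1/\sigma)_+\|_{L^1_g}$, integration over all trajectories gives (3.17). ∎

We can now improve (3.1) for everything except the harmonic field.

**Lemma 3.5.** *For large $s$ and $q=2,\infty$,*
$$
\big\||u|+|A|+|\mathcal F|+|\partial\mathcal F|\big\|_{L^2_g}\le C\kappa/s,\tag{3.19}
$$
$$
\|\mathcal B\|_q+\|\partial\mathcal B\|_q+\|\mathcal E_I\|_q+\|\nabla\mathcal E_I\|_2\le C\kappa^2/s,\tag{3.20}
$$
$$
\|\mathcal E-\mathcal E_H\|_q,\ \|\nabla(\mathcal E-\mathcal E_H)\|_q\le\tfrac34b.\tag{3.21}
$$

**Proof.** For the fields, (3.19) follows from (3.1), (3.16) and (2.1). By (2.3) and (3.7), along trajectories
$$|u|+|A|\le Ce^{-s/2}+C\int_1^se^{-(s-s')/2}(|\mathcal E|+|\nabla\mathcal E|)\,ds' .$$
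This gives the rest of (3.19). In particular $\|S\|_q\le C\kappa s^{-3/2}$ for $q=2,\infty$.

By (3.3), $R\le C\kappa\sqrt s+O(1)$. By (3.8), (3.9) and Lemma 3.4, there is therefore an absolute $C_1$ such that the pieces with $\lambda<e^{-C_1\kappa\sqrt s}$ or $k>\kappa\sqrt s$ contribute $O(s^{-2})$ to $\mathcal B$ and $\partial\mathcal B$ in $L^q$. At most $C\kappa\sqrt s$ pieces remain, and each is bounded by $C\kappa s^{-3/2}$ due to (3.8). Together with Lemma 2.3, this proves (3.20).

We apply (2.7) with $\ell=\Lambda^{-1}s^{-C_*}$, for a large $C_*$, to $\sigma\ge0$ and to $\partial_s\mathcal B+\mathcal B$. By (3.3), (3.16) and (3.20),
$$
\|\nabla\mathcal E_C\|_\infty+\|\nabla\mathcal E_I\|_\infty\le\Big(\frac2\pi+C\kappa^2\Big)b+C\sqrt{\frac Ms}+O\Big(\frac{\log s}s\Big).
$$
This is at most $3b/4$ for small $\kappa$, small $\varepsilon$ and large $s$. By Lemma 2.3, the other norms in (3.21) are at most $C\sqrt{M/s}+C/s$. ∎

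**Lemma 3.6.** *We have $R(s)\le\log s+O(1)$, and $p^0\lesssim s$ on the support of $g$.*

**Proof.** Let $\Pi(s)$ and $\bar r(s)$ be the maxima of $p^0$ and $r$ on the support. We have $P\in\mathbb H$ and $\operatorname{dist}(y,P)\le|u|\le Cb$. So a particle with $p^0=\Pi$ satisfies $r\ge\bar r-Cb$.

Moving radially from this particle to $\partial B_{\bar r}$ changes $\mathcal E\cdot\partial_r$ by at most $Cb^2$. By (2.2), (2.6), (3.16) and (3.20), for almost every large $s$,
$$
\dot\Pi\le\frac M{2\pi}+\cosh r\,\Big(\frac12\|\sigma\|_\infty+\frac{C\kappa^2}s\Big)\le\frac M{2\pi}+\frac{3\Pi}{4s}.
$$
Hence $\Pi\lesssim s$, which gives both claims. ∎

## 4 Proof of the convergence result

### 4.1 Estimates for the radiated energy

Let $\mathcal E_r,\mathcal E_\vartheta$ be the orthonormal polar components of $\mathcal E$. The conservation of Minkowski energy involves the particle density $\int p^0g\,du$ and the field density
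$$\mathcal T=\tfrac12\cosh r\,|\mathcal F|^2+\sinh r\,\mathcal E_\vartheta\mathcal B\ \ge\ \tfrac12\cosh r\,\mathcal E_r^2 .$$
The radial flux of field energy is
$$\mathcal T_r=\cosh r\,\mathcal E_\vartheta\mathcal B+\tfrac12\sinh r\,(\mathcal E_\vartheta^2+\mathcal B^2-\mathcal E_r^2).$$
These expressions are obtained by contracting the energy momentum tensor with $\partial_t=\cosh r\,y-\sinh r\,\partial_r$.

We measure the flux far outside the cloud. Let $L(s)=15\log s$ and $\chi=\int_0^1\mathbf 1_{B_{L+a}}\,da$. Set
$$
W=\iint p^0g\,du\,dy+\int\chi\mathcal T\,dy,\qquad \mathcal R=\int_L^{L+1}\!\!\int_0^{2\pi}\sinh^2r\,(\mathcal E_\vartheta+\mathcal B)^2\,d\vartheta\,dr .
$$

**Lemma 4.1.** *For large $s_1$ and $s\ge s_1$,*
$$
\int\cosh r\,\sigma\,dy+\frac14\int_{s_1}^s\mathcal R\,ds'\le\frac{M^2}{4\pi}(s+\log s)+W(s_1)+O\big(\sqrt M+s_1^{-1}\big).\tag{4.1}
$$

**Proof.** Let $r\ge L(s)$. By Lemmas 3.2 and 3.6, at all times up to $s$,
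$$|\mathcal B|+|\nabla\mathcal B|+|\partial_\vartheta\mathcal B|\lesssim s^{4/3}e^{-r/3}\le s^{-3}.$$
In this region (2.1) gives $\partial_s(\sinh r\,\mathcal E_r)=\partial_\vartheta\mathcal B$ and $\partial_s\mathcal E_\vartheta=-\partial_r\mathcal B$. Integrating from (2.4), we obtain
$$
|\mathcal B|+|\mathcal E_\vartheta|+\Big|\sinh r\,\mathcal E_r-\frac M{2\pi}\Big|\lesssim s^{-2}.\tag{4.2}
$$
Replacing $\cosh r$ by $\sinh r$ in $\sinh r\,\mathcal T$ and $\sinh r\,\mathcal T_r$ causes an error of at most $C|\mathcal F|^2$. Therefore
$$
\begin{aligned}
\dot W&=\int_L^{L+1}\!\!\int_0^{2\pi}(\dot L\mathcal T-\mathcal T_r)\sinh r\,d\vartheta\,dr\\
&=\frac{M^2}{4\pi}(1+\dot L)-\frac{1-\dot L}2\,\mathcal R+O(s^{-2}).
\end{aligned}\tag{4.3}
$$

For $r\ge R$, the flux of $\mathcal E$ through $\partial B_r$ is $M$. By the Cauchy–Schwarz inequality,
$$\int\chi\mathcal T\,dy\ge\frac{M^2}{4\pi}(L-R).$$
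Moreover, $p^0\ge\cosh r-|u|\sinh r$. By (3.19) and Lemma 3.6, $\iint|u|\sinh r\,g\lesssim\sqrt M$. We integrate (4.3) and use $R\le\log s+O(1)$ to get (4.1). ∎

Next we show that the harmonic field cannot persist without radiating.

**Lemma 4.2.** *For large $s$,*
$$
\|\mathcal E_H(s)\|_2^2\lesssim\int_{s-1}^s\mathcal R\,ds'+s^{-3/2},\qquad \Big|\frac d{ds}\|\mathcal E_H\|_2\Big|\lesssim s^{-3/2}.\tag{4.4}
$$

**Proof.** By (3.19), $\|S\|_1\lesssim1/s$. We use (3.8) for the pieces $\mathcal B_\lambda$ and for $k\le60\log s$, and (3.9) for larger $k$. This gives
$$\|\mathcal B\|_{L^1(B_{L+1})}\lesssim s^{-1}\log s .$$

Since $\nabla^\perp z^m=-i\nabla z^m$, Green's formula and (2.1) give, for $r\ge R$,
$$
i\mu_m=\int_0^{2\pi}\sinh r\,(i\mathcal E_r+\mathcal E_\vartheta)z^m\,d\vartheta+\int_{B_r}(\partial_s\mathcal B+\mathcal B)z^m\,dy .
$$
We average over $r\in[L,L+1]$ and use (4.2). Uniformly in $m\ge1$,
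$$
i\mu_m=c_m+\frac d{ds}\int\chi\mathcal Bz^m\,dy+O\Big(\frac{\log s}s\Big),
$$
where
$$c_m=\int_L^{L+1}\!\!\int_0^{2\pi}\sinh r\,(\mathcal E_\vartheta+\mathcal B)z^m\,d\vartheta\,dr .$$
Bessel's inequality gives $\sum|c_m|^2\le2\pi\mathcal R$.

The hyperbolic gradients $\nabla z^m$ are uniformly bounded. Hence $\dot\mu_m=\int J\cdot\nabla z^m\,dy=O(1/s)$. Integrating over $[s-1,s]$, we find
$$|\mu_m(s)|\le\int_{s-1}^s|c_m|\,ds'+O\Big(\frac{\log s}s\Big).$$
We use this for $m\le s^2$. For larger $m$, Lemma 3.6 gives $|\mu_m|\le e^{-cm/s}$. Now (2.5) yields the first estimate.

The fields $m^{-1/2}\nabla z^m$ are orthogonal and bounded in $L^2$. So the derivative in (4.4) is at most
$$C\|J\|_2\le C\|\sigma\|_\infty^{1/2}\|u\|_{L^2_g}\lesssim s^{-3/2}. \qquad∎$$

### 4.2 Convergence for times $s<s_*$

Let $\bar\sigma$ be $1/s$ times the indicator function of the centered ball of area $Ms$. Among densities of mass $M$ bounded by $1/s$, it minimizes $\int\cosh r\,\sigma\,dy$. By (4.1), $\sigma$ is almost a minimizer.

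**Lemma 4.3.** *We have $\|\sigma-\bar\sigma\|_1\lesssim(s^{-1}\log2s)^{1/2}$.*

**Proof.** We may assume that $s$ is large. By (3.6) and (3.19), $\|Q\|_{L^1_g}\lesssim s^{-2}$. So (3.17) gives $D\lesssim\log s$.

Let $a(y)=2\pi(\cosh r-1)$. Then $\int a\bar\sigma\,dy=M^2s/2$. Using (4.1) with a fixed $s_1$, we get
$$\int(a-Ms)(\sigma-\bar\sigma)\,dy\lesssim\log s .$$
The negative part of the integrand is at most $M(s\sigma-1)_+$, whose integral is at most $D$. Hence
$$\int|a-Ms|\,|\sigma-\bar\sigma|\,dy\lesssim\log s .$$
The set $\{|a-Ms|\le\delta\}$ has area at most $2\delta$. Thus $\|\sigma-\bar\sigma\|_1\lesssim\delta/s+\delta^{-1}\log s$, and we optimize in $\delta$. ∎

The bound $D\lesssim\log s$ is too weak to control $\mathcal E_H$. We remove the logarithm by comparing the motion with the field of the limit profile,
$$\bar{\mathcal E}=s^{-1}\tanh(r/2)\,\partial_r .$$
This field is smooth, and its derivatives are $O(1/s)$. The eigenvalues of $s\nabla\bar{\mathcal E}$ are $1/(1+\cosh r)$ and $\cosh r/(1+\cosh r)$. Therefore
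$$
\operatorname{div}\bar{\mathcal E}=\frac1s,\qquad\operatorname{tr}\big((\nabla\bar{\mathcal E})^2\big)-|\bar{\mathcal E}|^2=\frac2{s^2(1+\cosh r)^2}.\tag{4.5}
$$
The last function is integrable over $\mathbb H$, because the curvature cancels the leading inertial correction.

**Lemma 4.4.** *We have*
$$
\|\mathcal E-\bar{\mathcal E}\|_{L^1_g}\lesssim s^{-6/5},\qquad D(s)\lesssim1+\int_1^s\|\mathcal E_H\|_2^2\,ds' .\tag{4.6}
$$

**Proof.** Write $\mathcal E-\bar{\mathcal E}=\mathcal E_H+\mathcal Y$. By Lemma 4.3, $\|\sigma-\bar\sigma\|_1\lesssim s^{-2/5}$, and so $\|\sigma-\bar\sigma\|_2\lesssim s^{-7/10}$.

The field $-\nabla G\bar\sigma$ equals $\bar{\mathcal E}$ on the support of $\bar\sigma$. Outside it equals $M\partial_r/(2\pi\sinh r)$. There, both fields and their gradients are $O(1/s)$, and $\sigma$ has mass $O(s^{-2/5})$. By Lemma 2.3, (3.16) and (3.20), we conclude
$$
\big\||\mathcal Y|+|\nabla\mathcal Y|\big\|_{L^2_g}\lesssim s^{-6/5}.\tag{4.7}
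$$

Radial densities produce no harmonic field, so $\mathcal E_H$ is generated by $\sigma-\bar\sigma$. The kernels of $\mathcal E_H$ and $\nabla\mathcal E_H$ are bounded by $C(1-|z|^2)/|1-z\bar z'|$, whose integral over $B_R$ is at most $CR^2$. Thus $\mathcal H=|\mathcal E_H|+|\nabla\mathcal E_H|$ satisfies
$$
\|\mathcal H\|_{L^1_g}\lesssim s^{-1}R^2\|\sigma-\bar\sigma\|_1\lesssim s^{-6/5},\qquad \|\mathcal H\|_{L^2_g}^2\lesssim s^{-1}\|\mathcal E_H\|_2^2 .\tag{4.8}
$$
This proves the first claim.

Let $\mathcal Z=|u-\bar{\mathcal E}|+|A-\nabla\bar{\mathcal E}|$. By (2.3) and (3.7), along trajectories
$$
\dot{\mathcal Z}\le-\mathcal Z+\mathcal H+|\mathcal Y|+|\nabla\mathcal Y|+O\big(s^{-1/2}(|u|+|A|)+s^{-2}\big).
$$
Duhamel's formula, (3.19), (4.7) and (4.8) give
$$
\|\mathcal Z\|_{L^1_g}\lesssim s^{-6/5},\qquad\int_1^ss'\|\mathcal Z\|_{L^2_g}^2\,ds'\lesssim1+\int_1^s\|\mathcal E_H\|_2^2\,ds' .
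$$

By (4.5), $|e^{\operatorname{tr}A}-1-1/s|\lesssim\mathcal Z+|A|^2$. By (3.19) and (3.20), the right side of (3.6) is $O(s^{-5/2})$ in $L^1_g$. Using (4.5) again, we find
$$
\|Q\|_{L^1_g}\lesssim s^{-5/2}+s^{-1}\|\mathcal Z\|_{L^1_g}+\|\mathcal Z\|_{L^2_g}^2 .
$$
Inserting these bounds into (3.17) proves the second claim. ∎

### 4.3 Convergence for arbitrary times

It remains to compare the energy which the particles need with the energy which is available.

**Proposition 4.5.** *Let $\delta>0$. If $\varepsilon$ is sufficiently small, then $\|\mathcal E_H(s)\|_2\le\delta s^{-1/2}$ for all $s<s_*$.*

**Proof.** Let $m(r)=\int_{B_r}\sigma\,dy$. By the definition of $D$,
$$2\pi(\cosh r-1)=|B_r|\ge(s+\log s)\,m(r)-D .$$
Since $\int m(r)\sigma\,dy=M^2/2$, it follows that
$$
\int\cosh r\,\sigma\,dy\ge\frac{M^2}{4\pi}(s+\log s)-\frac{MD}{2\pi}.
$$
Both growing terms cancel against those in (4.1). Therefore
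$$\int_{s_1}^s\mathcal R\,ds'\lesssim MD(s)+W(s_1)+\sqrt M+s_1^{-1}.$$

Let $V(s)=\int_1^s\|\mathcal E_H\|_2^2\,ds'$. By (4.4) and (4.6),
$$
V(s)\lesssim V(s_1+1)+W(s_1)+s_1^{-1/2}+\sqrt M+MV(s),
$$
with a constant independent of $s_1$. For small $M$ the last term is absorbed. For fixed $s_1$, the first two terms tend to zero with $\varepsilon$ by Lemma 2.1. Choosing first $s_1$ and then $\varepsilon$, we make $\sup_{s<s_*}V(s)$ as small as we wish.

We may assume $\delta\le1$. On bounded time intervals the claim follows from Lemma 2.1. Suppose that it fails at a large time $s$. By the second estimate in (4.4), $\|\mathcal E_H\|_2\ge\delta s^{-1/2}/2$ on $[(1-c\delta)s,s]$. Then $V(s)\ge c\delta^3/4$, which is impossible for small $\varepsilon$. ∎

**Proof of Theorem 1.1.** By (2.5) and Proposition 4.5, the norms of $\mathcal E_H$ and $\nabla\mathcal E_H$ in $L^2$ and $L^\infty$ are at most $b/8$ for small $\varepsilon$. With (3.20) and (3.21), all norms in (3.1) are then at most $7b/8$ for large $s$. By Lemma 2.1 the same holds for the remaining times. By continuity and the continuation criterion, $s_*=\infty$. Together with the compact region in Lemma 2.1 and the Coulomb exterior, this gives a global solution.

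On the support of $f$, Lemma 3.6 gives $\tau\le t=\tau\cosh r\lesssim\tau s$. Hence $s/\log t\to1$ uniformly there. Since $dp/p^0=du/\sqrt{1+|u|^2}$,
$$
\rho\le C\tau^{-2}\sigma\cosh r=Ct^{-2}\sigma\cosh^3r .
$$
Now (3.16) and Lemma 3.6 give the upper bounds in (i). For $|x|\le t/2$ the radius $r$ is bounded, so (3.16) and (3.1) give (ii).

To prove (iii), we regard tangent vectors as elements of Euclidean $\mathbb R^3$. On the support, this increases their length by a factor of at most $2\cosh r\lesssim s$. A direct computation gives
$$s\bar{\mathcal E}-y=-\big(1,\ \tanh(r/2)\cos\vartheta,\ \tanh(r/2)\sin\vartheta\big).$$
Hence (2.2) implies
$$
\Big|\frac d{ds}\frac Ps\Big|\lesssim|\mathcal E-\bar{\mathcal E}|+s^{-1/2}|u|+s^{-2}.
$$
By (4.6) and (3.19), the right side is $O(s^{-6/5})$ in $L^1_g$. Thus $P/s$, and therefore $p/\log t$, converges along almost every trajectory.

We have $|P-y|/s\lesssim|u|\to0$. By Lemma 4.3, the law of $v_\infty$ is therefore the limit of the law of the spatial part of $y/s$ under $\bar\sigma\,dy$. This law has the density $(s^{-2}+|v|^2)^{-1/2}$ on a disc whose radius tends to $M/2\pi$. This proves (iii).

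The lower bound for the momenta follows from (iii). Moreover, for large $t$, a charge of at least $M/4$ has $|p|\ge M\log t/(4\pi)$. These particles satisfy
$$0<t^2-|x|^2=\frac{t^2}{\cosh^2r}\le\frac{Ct^2}{M^2(\log t)^2}.$$
They lie in an annulus of area at most $Ct^2/(M\log t)^2$. Hence $\|\rho(t)\|_\infty\ge M^3(\log t)^2/(Ct^2)$, which completes the proof. ∎
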